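\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Bb}{\mathbb B}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}

\title{Exact Simulation of Multivariate Diffusions:\\ The Dini Condition is Necessary and Sufficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We simulate a nonexplosive diffusion exactly from finitely many evaluations of its coefficients. The drift need only be measurable and locally bounded, and the diffusion matrix positive definite and locally Dini continuous, with known local bounds. Under uniform H\"older bounds the cost is linear in the horizon, is polynomial in the dimension and has exponential tails. In dimension at least two the Dini condition is sharp. For any modulus of continuity that fails it, exact simulation is impossible, and no unbiased importance sampler has an integrable product of weight and cost.
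\end{abstract}

\section{Introduction}

Consider a diffusion in an open set $D\subseteq\R^d$, given by
\begin{equation}\label{eq:sde}
\mathrm dX_t=b(t,X_t)\dd t+\sigma(t,X_t)\dd B_t,\qquad X_0=x_0,\quad t\in[0,T],
\end{equation}
where $B$ is a $d$-dimensional Brownian motion, and write $\gamma=\sigma\sigma^{T}$. Monte Carlo methods for $X$ usually discretise time, which biases their output. The goal of this paper is to determine for which coefficients the bias can be removed by an algorithm that evaluates $b$ and $\gamma$ at finitely many points.

The exact algorithm of \cite{BR,BPR} uses rejection sampling on path space. It requires a change of variables that makes $\gamma$ constant and $b$ a gradient, which is rarely available when $d\ge2$. Path-space rejection has recently been developed further in \cite{CCRZ}, but Girsanov's theorem can correct only the drift.

A second approach gives up exact samples in favour of unbiased weighted ones \cite{Wagner,BK,AK,HTT}. Fearnhead, {\L}atuszy\'nski, Roberts and Sermaidis \cite{FLRS} introduced continuous-time importance sampling (CIS), which handles a state-dependent $\gamma$. Their main stability result, Theorem 6.4, shows that the CIS weight is in $L^p$. It assumes uniform ellipticity, a bound on $\sigma^{-1}b$, a H\"older condition, and bounds on first derivatives of $b$ and on first and second derivatives of $\gamma$. The weights may be negative, and the error is observed there to grow superlinearly with $T$.

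Exact samplers for general multivariate diffusions began with Blanchet and Zhang \cite{BZ}, whose algorithm has infinite expected cost. The strongest result we know of is due to Blanchet, Jin and Liu \cite{BJL}. They sample $X$ at $m$ prescribed times with expected cost $O(T+m)$, show that this order is optimal, and also treat bridges. They assume that $b$ and $\sigma$ are bounded with bounded continuous first derivatives, and that $\gamma$ is uniformly elliptic. Their rejection constant contains a factor exponential in $d$.

In this paper we first remove the global bounds and the differentiability. Theorem~\ref{thm:main} gives an exact sampler whenever $b$ is measurable and locally bounded, $\gamma$ is positive definite and locally Dini continuous, and $X$ does not explode. Under the assumptions of either \cite{FLRS} or \cite{BJL} the cost is $O(T+m)$ with exponential tails. For uniform H\"older bounds it is polynomial in $d$. In particular, the $L^p$ weights of \cite{FLRS} can be replaced by the constant $1$.

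We then show that the regularity cannot be lowered. Let $d\ge2$ and let $\omega$ be a modulus of continuity with $\int_0^1\omega(r)r^{-1}\dd r=\infty$. Theorem~\ref{thm:lower} shows that no algorithm samples exactly from all uniformly elliptic diffusions whose matrix has modulus $\omega$, even if its expected cost is allowed to be infinite. Signed weights do not help: if $W$ is the weight and $N$ the number of evaluations, then $\E[|W|N]=\infty$ for some such diffusion. Thus the Dini condition is the exact limit both of exact simulation and of stability results like that of \cite{FLRS}.

Several ingredients come from earlier work. Our density estimator is the bounded randomised parametrix of \cite{BJL}, adapted to Dini coefficients and with the dimension tracked; see \cite{DKL} for the parametrix under a Dini condition. Halving an interval whose increment is large is also used in \cite{BJL}. Locating the finitely many large L\'evy--Ciesielski coefficients of a path is an idea from \cite{BCD}, and localisation of exact algorithms in one dimension appears in \cite{CH}. The new element of the algorithm is an exactly simulable stopping time that confines a multivariate diffusion to a ball.

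Section~\ref{sec:idea} explains the construction informally, and Section~\ref{sec:setup} fixes the setting. Section~\ref{sec:step} constructs one step of the algorithm for coefficients close to those of Brownian motion, and Section~\ref{sec:general} treats general diffusions. Necessity is proved in Section~\ref{sec:lower}. Section~\ref{sec:examples} gives examples and Section~\ref{sec:discussion} lists what remains open. Two Gaussian estimates are proved in the Appendix.

\section{Intuitive derivation: from signed weights to a stopping rule}\label{sec:idea}

This section is informal and is not used in the proofs. Over a short interval a rescaled diffusion is close to Brownian motion. The parametrix series then gives an unbiased estimator of the transition density which is positive for increments of ordinary size, and so can be used in a rejection step. An interval with a larger increment can be halved.

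With only local bounds there is a further obstacle: in any fixed time the path may reach a region where the coefficients are very different. We therefore stop at the first time that a dyadic increment violates a prescribed modulus of continuity. Up to that time the path is confined to a ball. The time is a dyadic rational, so no exit distributions are needed. To find it we must certify that infinitely many increments are small, which we do by inclusion--exclusion.

The Dini integral enters as the mass of the parametrix kernel. To see why it is unavoidable, note that changing $\gamma$ by $\omega(r)$ at distance $r$ from $y$ can change the density of $X_T$ at $y$ by a relative amount of order $\omega(r)$. An exact sampler that outputs $y$ must therefore inspect that distance with probability of order $\omega(r)$. The sum of these probabilities over dyadic $r$ is finite precisely under the Dini condition.

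\section{Setup}\label{sec:setup}

\subsection{Notation}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, $P:Q=\mathrm{tr}(P^TQ)$, and $\Bb(c,r)$ for a closed ball. The centred Gaussian density with covariance $\Sigma$ is $\varphi_\Sigma$, and $\varphi_u=\varphi_{u\Id}$ for $u>0$. In Sections \ref{sec:setup}--\ref{sec:general}, the letters $c,C$ denote positive absolute constants, independent of $d$.

A \emph{modulus} is a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ that vanishes only at $0$. In particular $\omega(r)/r$ is nonincreasing. The modulus is \emph{Dini} if
\[
\Omega(r):=\int_0^r\frac{\omega(s)}s\dd s<\infty .
\]
In that case $\omega\le\Omega$, and $\Omega$ is an increasing bijection of $[0,\infty)$.

For a dyadic interval $I=[s,t]\subseteq[0,1]$ with left and right halves $I',I''$, put
\[
z_I=\frac{X_t-X_s}{\sqrt{t-s}},\qquad \xi_I=\frac{z_{I'}-z_{I''}}{\sqrt2}.
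\]
Then
\begin{equation}\label{eq:haar}
z_{I'},\,z_{I''}=\frac{z_I\pm\xi_I}{\sqrt2},\qquad |z_{I'}|^2+|z_{I''}|^2=|z_I|^2+|\xi_I|^2 .
\end{equation}
A dyadic interval $J\subseteq I$ has \emph{depth $j$ in $I$} if $|J|=2^{-j}|I|$. Finally, set
\[
R=20\sqrt d,\qquad \ell=17R,\qquad v=1+R^{-2},\qquad \psi_u=\varphi_{vu}.
\]
Direct comparison of the densities gives
\begin{equation}\label{eq:compare}
\varphi_1\le1.01\,\psi_1\ \text{ on }\R^d,\qquad \psi_1\le2\varphi_1\ \text{ on }\Bb(0,R).
\end{equation}

\subsection{Cost and weak solutions}

As in \cite{BJL}, algorithms compute with exact real numbers and learn about the coefficients only through \emph{queries}, each of which returns $(b,\gamma)(t,x)$. The \emph{cost} is the number of queries and elementary operations. The latter are arithmetic, comparisons, square roots, exponentials, logarithms, uniform and Gaussian draws, and the standard operations on $d$-vectors and $d\times d$ matrices, which take $O(d^3)$ scalar steps each. We also count as elementary the evaluation of the bounds supplied to the algorithm, including $\omega$, $\Omega$ and $\Omega^{-1}$. For a H\"older modulus these three functions are powers.

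A routine is \emph{light} if its cost $K$ satisfies $\E e^{cK}\le2$ for an absolute $c>0$ and every input. If light routines are called successively with fresh randomness, then
\begin{equation}\label{eq:light}
\Pp(\text{the first $n$ calls cost more than }u)\le2^ne^{-cu}.
\end{equation}
Hence a sequence of calls to light routines is light whenever the number of calls has a uniform exponential tail.

We use the following facts from \cite[Chapters 6, 7 and 10]{SV}. If $b$ is bounded and Borel, and $\gamma$ is bounded, uniformly continuous and uniformly positive definite, then \eqref{eq:sde} has a weak solution from every starting point, unique in law. Its law up to the exit time from a ball depends only on the coefficients in that ball. By localisation, if $b$ is locally bounded and $\gamma$ is continuous and positive definite on $[0,T]\times D$, there is a unique weak solution up to the time at which it leaves every compact subset of $D$. This solution is strong Markov.

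\section{Exactness and stability of a single step}\label{sec:step}

Throughout this section the time interval is $[0,1]$ and $D=\R^d$. The coefficients are \emph{flat}, meaning that for a given Dini modulus $\omega$,
\begin{equation}\label{eq:flat}
\begin{gathered}
|b|\le\eps/\sqrt d,\qquad \|\gamma-\Id\|\le\eps/d,\qquad \Omega(\ell)\le\eps/d,\\
\|\gamma(t,y)-\gamma(s,x)\|\le\omega\big(|y-x|+|t-s|^{1/2}\big).
\end{gathered}
\end{equation}
The absolute constant $\eps$ is fixed once and for all by the next lemma, which is proved in the Appendix.

\begin{lemma}\label{lem:p}
If $\eps>0$ is small enough, then $X$ has transition densities $p(s,x;t,y)$, and a light routine returns an unbiased estimator $\hat p$ of $p(s,x;t,y)$ that always satisfies
\[
|\hat p-\varphi_{t-s}(y-x)|\le\tfrac18\psi_{t-s}(y-x).
\]
In particular, $|\hat p|$ and $|p|$ are at most $2\psi_{t-s}(y-x)$.
\end{lemma}

\subsection{Calm intervals}

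\begin{defi}
A dyadic interval $I$ is \emph{calm} if $|z_I|\le R$ and $|\xi_J|^2\le(j+1)R^2$ for every $j\ge0$ and every $J$ of depth $j$ in $I$.
\end{defi}

For $I=[s,t]$, let $g_I(x,\cdot)$ be the sub-density of $z_I$ on the event that $I$ is calm, given $X_s=x$. It vanishes outside $\Bb(0,R)$.

\begin{lemma}\label{lem:g}
There are a version of $g_I$ and a light routine which, for $|z|\le R$, returns an unbiased estimator $\hat g_I$ of $g_I(x,z)$ with $0\le\hat g_I\le\frac32\varphi_1(z)$.
\end{lemma}

\begin{proof}
Put $y=x+\sqrt{t-s}\,z$. Call an interval $J$ of depth $j$ in $I$ \emph{violated} if $|\xi_J|^2>(j+1)R^2$, and let $V$ be the set of violated intervals. The endpoints and midpoints of a set $S$ of $m$ intervals cut $I$ into at most $3m+1$ cells. The event $\{S\subseteq V\}$ depends only on the path at the cut points. So the sub-density of $X_t$ on this event is
\[
p_S(y)=\psi_{t-s}(y-x)\,\E^{\rm br}\Big[\one\{S\subseteq V\}\prod_{\rm cells}\frac p\psi\Big].
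\]
Here $\E^{\rm br}$ refers to the Brownian bridge with variance parameter $v$ from $(s,x)$ to $(t,y)$, and each ratio is evaluated at the two ends of its cell.

Under the bridge the $\xi_J$ are independent with density $\varphi_v$. For a violated $J$ of depth $j$,
\begin{equation}\label{eq:tilt}
\frac{\varphi_v(\xi_J)}{\varphi_{2v}(\xi_J)}=2^{d/2}e^{-|\xi_J|^2/(4v)}\le2^{d/2}e^{-99d(j+1)}\le2^{-10(j+1)}.
\end{equation}
Thus $\Pp(S\subseteq V)\le2^{3m+1}\prod_{J\in S}2^{-10(j+1)}$, which is summable over all finite $S$. Hence $\E2^{|V|}<\infty$, and inclusion--exclusion gives
\[
g_I(x,z)=|I|^{d/2}\sum_S(-1)^{|S|}p_S(y),\qquad p_\emptyset(y)=p(s,x;t,y).
\]

We estimate the terms with $S\ne\emptyset$ as follows. Draw $m\ge1$ with probability $2^{-m}$. Draw $J_1,\dots,J_m$ independently, giving each interval of depth $j$ probability $2^{-2j-1}$, and write $j_i$ for the depth of $J_i$. If two of them coincide, set $\Delta=0$. Otherwise draw each $\xi_{J_i}$ from $\varphi_{2v}$, draw $\xi_J$ from $\varphi_v$ for their remaining ancestors in $I$, and compute the path at the cut points by \eqref{eq:haar}. With independent estimators $\hat p$ on the cells, set
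\[
\Delta=\psi_{t-s}(y-x)\frac{(-2)^m}{m!}\prod_{i=1}^m\Big[2^{2j_i+1}\frac{\varphi_v(\xi_{J_i})}{\varphi_{2v}(\xi_{J_i})}\one\{J_i\in V\}\Big]\prod_{\rm cells}\frac{\hat p}\psi .
\]
Then $\E\Delta=\sum_{S\ne\emptyset}(-1)^{|S|}p_S(y)$. By \eqref{eq:tilt} each bracket is at most $2^{-9}$, so
\[
|\Delta|\le2^{m}\,2^{-9m}\,2^{3m+1}\psi_{t-s}(y-x)\le\tfrac1{16}\psi_{t-s}(y-x).
\]
Put $\hat g_I=|I|^{d/2}(\hat p(s,x;t,y)+\Delta)$. Lemma~\ref{lem:p} and \eqref{eq:compare} give $|\hat g_I-\varphi_1(z)|\le\psi_1(z)/4\le\varphi_1(z)/2$. Traversing the $J_i$ and their ancestors takes $O(\sum_i(j_i+1))$ operations and lists the cells in order, so the routine is light.
\end{proof}

\subsection{Trees}

A \emph{tree} is a finite, possibly empty, set $\T$ of dyadic subintervals of $[0,1]$ that contains the ancestors of each of its members. Its \emph{leaves} are the maximal dyadic intervals not in $\T$. A tree with $n$ members has $n+1$ leaves, which partition $[0,1]$, and there are at most $4^n$ such trees. The values $z_I$ at the leaves determine $z_J$ and $\xi_J$ for all $J\in\T$.

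Given these values, $\T$ is \emph{justified} if every $J\in\T$ has one of the following properties:
\begin{itemize}
\item[(i)] $|z_J|>R$;
\item[(ii)] for some $j\ge0$, some $K\in\T$ of depth $j$ in $J$ has $|\xi_K|^2>(j+1)R^2$.
\end{itemize}
The next lemma shows that a large justified tree is very unlikely.

\begin{lemma}\label{lem:energy}
If $\T$ is justified and has $n\ge1$ members, then
\[
\mathcal E:=\sum_{\rm leaves}|z_I|^2\ge\frac{nR^2}{14}
\qquad\text{and}\qquad
\prod_{\rm leaves}\frac{2\psi_1(z_I)}{\varphi_{2v}(z_I)}\le2^{-7n}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:haar}, $\sum_{K\in\T}|\xi_K|^2\le\mathcal E$. A given $K$ serves in (ii) for at most $|\xi_K|^2/R^2$ intervals $J$. So at most $\mathcal E/R^2$ members satisfy (ii).

For (i), let $\Phi(u)=13\min(u^2,u/2)$, and let $u,u',u''$ be the values of $|z|/R$ on a member $J$ and on its two halves. We claim that
\begin{equation}\label{eq:potential}
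\Phi(u)+\one\{u>1\}\le\Phi(u')+\Phi(u'').
\end{equation}
The function $\Phi(\sqrt{\cdot}\,)$ is increasing and concave and vanishes at $0$, so it is subadditive. As $u^2\le u'^2+u''^2$, this proves the claim for $u\le1$. For $u>1$ use $u'+u''\ge\sqrt2u$ and $\Phi(a)\ge13(a/2-1/16)$ to obtain
\[
\Phi(u')+\Phi(u'')\ge13\big(u/\sqrt2-1/8\big)\ge13u/2+1 .
\]
Summing \eqref{eq:potential} over $\T$ telescopes. It shows that at most $\sum_{\rm leaves}\Phi(|z_I|/R)\le13\mathcal E/R^2$ members satisfy (i). Hence $n\le14\mathcal E/R^2$.

Since $n+1\le2n$ and $R^2/(56v)\ge7d$, the product in the statement is
\[
2^{(1+d/2)(n+1)}e^{-\mathcal E/(4v)}\le\big(2^{2+d}e^{-7d}\big)^n\le2^{-7n}.\qedhere
\]
\end{proof}

\subsection{The algorithm}

Call an interval $J$ of depth $j$ in $[0,1]$ \emph{steep} if $|z_J|>3R\sqrt{j+1}$. For a continuous path define
\begin{equation}\label{eq:tau}
\tau=1\wedge\inf\{t:\ t\text{ is the right endpoint of a steep interval}\}.
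\end{equation}

\begin{description}
\item[Algorithm 1:] \emph{A single step.}
\item[\it Input:] Flat coefficients and their modulus. The starting point is $0$.
\item[\it Iterate:] Repeat until a proposal is accepted.
\begin{enumerate}
\item Starting from $[0,1]$, split each interval independently with probability $1/4$, and continue with its halves. Let $\T$ be the set of split intervals and $n=|\T|$.
\item Put $q=\varphi_1$ if $n=0$, and $q=\varphi_{2v}$ otherwise. Draw independent $z_I\sim q$ at the leaves, and compute the path at their endpoints.
\item Reject if $\T$ is not justified, or if $|z_I|>R$ at some leaf.
\item Generate $\hat g_I$ independently at each leaf, and accept with probability
\[
\alpha=\frac23\Big(\frac{16}3\Big)^n\prod_{\rm leaves}\frac{\hat g_I}{q(z_I)} .
\]
\end{enumerate}
\item[\it Output:] The earliest right endpoint of a steep member of $\T$ (or $1$ if there is none), and the value of the path there.
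\end{description}

\begin{theorem}\label{thm:step}
Every continuous path started at $0$ satisfies $\sup_{t\le\tau}|X_t|<16R$. For flat coefficients, Algorithm 1 is light and its output has the law of $(\tau,X_\tau)$. Moreover, the infimum in \eqref{eq:tau} is almost surely over a finite set, and $\Pp(\tau=1)\ge1/2$.
\end{theorem}

\begin{proof}
If $t<\tau$ is dyadic, then $[0,t]$ is a union of non-steep intervals with distinct depths $j\ge1$. By the Cauchy--Schwarz inequality,
\[
|X_t|\le3R\sum_{j\ge1}\sqrt{j+1}\,2^{-j/2}\le3R\Big(\sum_{j\ge1}2^{-j/2}\sum_{j\ge1}(j+1)2^{-j/2}\Big)^{1/2}<15.3R .
\]
Continuity gives the first claim.

Let $\T^*$ be the set of dyadic intervals that are not calm and have no calm ancestor. We show that it is finite. If $|\T^*|\ge n$, choose a tree with $n$ members inside $\T^*$. For each member $J$ that fails to be calm because of some $\xi_K$, add all dyadic intervals between $J$ and $K$, including $K$. The added intervals satisfy (ii) with the same $K$, so the result is a justified tree with at least $n$ members. The bound $p\le2\psi$ and Lemma~\ref{lem:energy} show that a fixed tree with $k\ge1$ members is justified with probability at most $2^{-7k}$. Therefore
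\[
\Pp(|\T^*|\ge n)\le\sum_{k\ge n}4^k2^{-7k},\qquad n\ge1 .
\]
So $\T^*$ is finite almost surely, and is empty with probability at least $30/31$.

Next, $\T^*$ equals a given tree $\T$ if and only if $\T$ is justified and all its leaves are calm. Sufficiency is immediate. For necessity, the leaves of $\T^*$ are calm by definition. If a member $J$ fails to be calm because of $\xi_K$, then $K$ cannot lie inside a leaf, since that leaf would not be calm. Hence $K\in\T^*$, as required. By the Markov property, $\T^*$ and the increments at its leaves have joint density
\begin{equation}\label{eq:target}
\one\{\T\text{ is justified}\}\prod_{I=[s,t]\ {\rm leaf}}g_I(X_s,z_I).
\end{equation}

The proposal has density $4^{-n}(3/4)^{n+1}\prod q(z_I)$. When $n=0$, Lemma~\ref{lem:g} gives $\alpha\le1$. When $n\ge1$, we have $\hat g_I\le2\psi_1(z_I)$ by \eqref{eq:compare}, so Lemma~\ref{lem:energy} gives $\alpha\le(16/3)^n2^{-7n}\le1$. The proposal density times the mean acceptance probability is one half of \eqref{eq:target}. Thus each trial succeeds with probability $1/2$, and the accepted proposal has density \eqref{eq:target}.

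If $I$ is calm and $J$ has depth $j$ in $I$, then $|z_J|\le3R\sqrt{j+1}$. This follows by induction from \eqref{eq:haar}, because $(3+1)/\sqrt2<3$. So every steep interval belongs to $\T^*$. This identifies the output and proves the claims about $\tau$.

It remains to bound the cost. The proposed tree has $n$ members with probability at most $(3/4)^{n+1}$. Property (ii) can be checked in $O(n)$ operations: it says that $a_J>1$, where
\[
a_J=\max\{|\xi_J|^2/R^2,\ a_{J'}-1,\ a_{J''}-1\}
\]
and $a=0$ at the leaves. Lightness follows from Lemma~\ref{lem:g} and \eqref{eq:light}.
\end{proof}

\section{Exact simulation of general diffusions}\label{sec:general}

\subsection{Assumptions}

Following \cite{FLRS}, we measure regularity in the geometry induced by $\gamma$. Nothing below depends on the choice of its square root, and the algorithm uses the Cholesky factor.

\begin{assumption}[Local bounds]\label{ass}
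On $[0,T]\times D$ the drift $b$ is Borel and locally bounded, and $\gamma$ is continuous and positive definite. Almost surely, $X$ stays in a (random) compact subset of $D$ during $[0,T]$.

For each $x\in D$ we are given numbers $\rho_x,\Lambda_x>0$ and a Dini modulus $\omega_x$, all Borel in $x$, with the following properties.
\begin{itemize}
\item[(i)] For every $s\in[0,T]$, with $\sigma=\sigma(s,x)$, the ellipsoid $E(s,x)=x+\sigma\Bb(0,\rho_x)$ lies in $D$. For $y,y'\in E(s,x)$ and $t,t'\in[s,s+\rho_x^2]\cap[0,T]$,
\begin{align*}
|\sigma^{-1}b(t,y)|&\le\Lambda_x,\\
\big\|\sigma^{-1}\big(\gamma(t,y)-\gamma(t',y')\big)\sigma^{-T}\big\|&\le\omega_x\big(|\sigma^{-1}(y-y')|+|t-t'|^{1/2}\big).
\end{align*}
\item[(ii)] The following step size is bounded away from zero on compact subsets of $D$:
\[
h(x)=\min\Big\{\frac{\rho_x}\ell,\ \frac{\eps}{\sqrt d\,\Lambda_x},\ \frac{\Omega_x^{-1}(\eps/d)}\ell\Big\}^2 .
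\]
\end{itemize}
\end{assumption}

\begin{remark}
Such $\rho_x,\Lambda_x,\omega_x$ exist whenever $b$ is locally bounded and $\gamma$ is positive definite and locally Dini continuous for the distance $|y-y'|+|t-t'|^{1/2}$. One may take them constant on each layer of an exhaustion of $D$ by compact sets. No growth condition is involved.
\end{remark}

\subsection{The algorithm}

Fix $(s,x)$ and $0<\eta\le\min\{h(x),T-s\}$, and put $\sigma=\sigma(s,x)$. Let $\Pi$ be the nearest-point projection onto $\Bb(0,16R)$. Define
\begin{equation}\label{eq:rescale}
\begin{aligned}
\tilde b(t,z)&=\sqrt\eta\,\sigma^{-1}b(s+\eta t,\ x+\sqrt\eta\,\sigma\Pi z),\\
\tilde\gamma(t,z)&=\sigma^{-1}\gamma(s+\eta t,\ x+\sqrt\eta\,\sigma\Pi z)\,\sigma^{-T}.
\end{aligned}
\end{equation}
These coefficients are flat with modulus $\tilde\omega(r)=\omega_x(\sqrt\eta\,r)$. Indeed, $\ell\sqrt\eta\le\rho_x$, so Assumption~\ref{ass}(i) applies, and $\Pi$ is $1$-Lipschitz. The definition of $h$ gives $|\tilde b|\le\eps/\sqrt d$ and $\tilde\Omega(\ell)\le\eps/d$. Lastly $\tilde\gamma(0,0)=\Id$, so $\|\tilde\gamma-\Id\|\le\tilde\omega(16R+1)\le\tilde\Omega(\ell)$.

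\begin{description}
\item[Algorithm 2:] \emph{Exact simulation.}
\item[\it Input:] Times $0<t_1<\dots<t_m\le T$, the point $x_0$, and the bounds of Assumption~\ref{ass}.
\item[\it Initialise:] Set $s=0$ and $x=x_0$.
\item[\it Iterate:] Repeat until $s=t_m$.
\begin{enumerate}
\item Let $t_k$ be the first input time after $s$, and set $\eta=\min\{h(x),t_k-s\}$.
\item Run Algorithm 1 with the coefficients \eqref{eq:rescale}, obtaining $(\tau,z)$.
\item Replace $(s,x)$ by $(s+\eta\tau,\ x+\sqrt\eta\,\sigma(s,x)z)$. If now $s=t_k$, record $x$.
\end{enumerate}
\item[\it Output:] The recorded values.
\end{description}

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass}, Algorithm 2 terminates almost surely and its output has the law of $(X_{t_1},\dots,X_{t_m})$. Its cost $K$ satisfies the following bounds, with $C$ absolute.
\begin{itemize}
\item[(a)] If $F$ is Borel and $1/h(x)\le F(y)$ for all $s$, $x$ and $y\in E(s,x)$, then
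\[
\E K\le C\Big(m+\int_0^T\E F(X_t)\dd t\Big).
\]
\item[(b)] If $h\ge h_0>0$ on $D$, then $\Pp\big(K>C(m+T/h_0+u)\big)\le e^{-u}$ for all $u\ge0$.
\end{itemize}
\end{theorem}

\begin{remark}
If $\rho_x=\rho$, $\Lambda_x=\Lambda$ and $\omega_x(r)=\kappa r^\beta$ with $0<\beta\le1$, then (b) holds with
\[
1/h_0\le Cd\,\max\big\{\rho^{-2},\ \Lambda^2,\ (C\kappa d/\beta)^{2/\beta}\big\}.
\]
In the Lipschitz case, with $\rho,\Lambda,\kappa$ fixed, the expected number of queries is thus $O(m+Td^3)$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $X_s=x$, consider $\tilde X_t=\eta^{-1/2}\sigma^{-1}(X_{s+\eta t}-x)$. Until it reaches the sphere of radius $16R$, this process has the law of the diffusion with coefficients \eqref{eq:rescale}. By the first claim of Theorem~\ref{thm:step}, the pair $(\tau,\tilde X_\tau)$ is a function of the path stopped at that sphere. It therefore has the law of the output of Algorithm 1.

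Apply \eqref{eq:tau} repeatedly to the rescaled path of $X$, choosing $\eta$ as in Algorithm 2. This defines stopping times $0=S_0<S_1<\cdots$, which skip none of the $t_k$. By the strong Markov property, $(S_i,X_{S_i})_i$ has the law of the sequence produced by the algorithm.

Let $M$ be the number of steps. Call a step \emph{full} if $\tau=1$, and let $M_0$ be the number of full steps. Given the past, each step is full with probability at least $1/2$. A full step either ends at some $t_k$ or has length $h(X_{S_i})$. Since the path stays in a compact set, Assumption~\ref{ass}(ii) gives $M_0<\infty$. The conditional Borel--Cantelli lemma then gives $M<\infty$ almost surely. This proves termination and exactness.

During a step from $(s,x)$ the path stays in $E(s,x)$. Hence $M_0\le m+\int_0^TF(X_t)\dd t$. Also $\E M\le2\E M_0$, and $\E K\le C\E M$ because each step is light given the past. This proves (a).

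In case (b), $M_0\le m+T/h_0$. So $M$ is stochastically dominated by a sum of $\lceil m+T/h_0\rceil$ independent geometric variables of mean $2$. A Chernoff bound for this sum, together with \eqref{eq:light}, gives the claim.
\end{proof}

\section{Necessity of the Dini condition}\label{sec:lower}

In this section $d\ge2$, $b=0$, $x_0=0$, and $T>0$ is fixed. Constants may depend on $d$ and $T$. Let $\mathcal C_\omega$ be the class of time-homogeneous symmetric matrix fields on $\R^d$ with
\[
\|\gamma-\Id\|\le\tfrac12,\qquad\|\gamma(x)-\gamma(y)\|\le\omega(|x-y|).
\]
Write $\mu_\gamma$ for the law of $X_T$.

\begin{defi}
A \emph{weighted sampler} for $\mathcal C_\omega$ makes $N$ queries to $\gamma$ and returns $(W,Y)\in\R\times\R^d$. Its query points, its decision to stop and its output are Borel functions of a random seed and of the previous answers. For every $\gamma\in\mathcal C_\omega$ we require that $N<\infty$ almost surely, that $\E_\gamma|W|<\infty$, and that
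\[
\E_\gamma[Wf(Y)]=\mu_\gamma f\qquad\text{for all bounded Borel }f.
\]
The sampler is \emph{exact} if $W=1$.
\end{defi}

Computation between queries is unrestricted. An algorithm that returns a weight and a distribution, as CIS does, fits the definition once $Y$ is drawn from that distribution.

\begin{theorem}\label{thm:lower}
Suppose that $d\ge2$ and that $\omega$ is not Dini. For every weighted sampler for $\mathcal C_\omega$:
\begin{itemize}
\item[(a)] there is a smooth $\gamma\in\mathcal C_\omega$ with $\Pp_\gamma(W<0)>0$;
\item[(b)] there is a $\gamma\in\mathcal C_\omega$ with $\E_\gamma[|W|N]=\infty$.
\end{itemize}
\end{theorem}

When $\omega$ is Dini, $\mathcal C_\omega$ satisfies Assumption~\ref{ass} with $\rho_x=\Lambda_x=1$ and $\omega_x(r)=2\omega(2r)$. Theorems \ref{thm:main} and \ref{thm:lower} therefore give a complete answer for these classes.

\begin{cor}
For $d\ge2$ and any modulus $\omega$, the following are equivalent:
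\begin{itemize}
\item[(i)] $\omega$ is Dini;
\item[(ii)] $\mathcal C_\omega$ has an exact sampler;
\item[(iii)] $\mathcal C_\omega$ has an exact sampler with $\sup_\gamma\E_\gamma e^{cN}<\infty$ for some $c>0$;
\item[(iv)] $\mathcal C_\omega$ has a weighted sampler with $\E_\gamma[|W|N]<\infty$ for every $\gamma$.
\end{itemize}
\end{cor}

\begin{remark}
For CIS, \cite{FLRS} proves that $W\in L^p$ for some $p>1$ and that $N$ has all moments. By H\"older's inequality and (iv), no sampler has these two properties on a non-Dini class.
\end{remark}

Both parts of Theorem~\ref{thm:lower} use an indistinguishability principle, standard in information-based complexity \cite{TWW}. Suppose that $\gamma=\gamma'$ outside a closed set $A$, and run the sampler on both with the same seed. Then the event that no query falls in $A$ is the same for the two runs, and on it their outputs agree. This remains true if queries also return derivatives of $\gamma$ where they exist.

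\subsection{Nonnegative weights}

We use radial coefficients of the kind introduced by Gilbarg and Serrin \cite{GS}; see also \cite{EM}. For impossibility results on nonnegative estimators in a different setting, see \cite{JT}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}(a)]
Suppose that $W\ge0$ almost surely for every smooth $\gamma\in\mathcal C_\omega$. Fix $\rho>0$ and $0<r<\rho/8$. Let $\theta$ be the convolution of
\[
s\mapsto\tfrac12\min\big\{1,\ \omega((s-4r)_+),\ \omega((\rho/2-s)_+)\big\}
\]
with a smooth probability density supported in $[-r,r]$. Then $\theta$ is supported in $[3r,\rho]$, takes values in $[0,1/2]$ and has modulus $\omega/2$. By Fatou's lemma, $\int\theta(s)s^{-1}\dd s\to\infty$ as $r\to0$. Put
\[
\gamma(x)=\Id+\theta(|x|)(\Id-P_x),\qquad P_x=xx^T/|x|^2 .
\]
We have $\|P_x-P_y\|\le\min\{1,|x-y|/|x|\}$ and $\theta(|x|)\le\omega(|x|)/2$. Concavity of $\omega$ then shows that $\gamma\in\mathcal C_\omega$.

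Define
\[
\pi(x)=\exp\Big\{-(d-1)\int_{|x|}^\infty\frac{\theta(s)}s\dd s\Big\}.
\]
Since $\operatorname{div}P_x=(d-1)x/|x|^2$, we have $\operatorname{div}(\pi\gamma)=0$. The generator therefore equals $(2\pi(x))^{-1}\operatorname{div}(\pi\gamma\nabla)$, so $\pi(x)\dd x$ is invariant. Note that $\pi=1$ outside $\Bb(0,\rho)$, that $\pi=\pi(0)$ on $\Bb(0,r)$, and that $\pi(0)\to0$ as $r\to0$.

The translate $\gamma(\cdot-c)$ equals $\Id$ outside $A_c=\{x:3r\le|x-c|\le\rho\}$. By indistinguishability and $W\ge0$,
\[
\E_{\Id}\big[W;\ Y\in\Bb(c,r),\ \text{no query in }A_c\big]\le\mu_{\gamma(\cdot-c)}(\Bb(c,r))=\Pp_\gamma\big(X_T\in\Bb(0,r)\mid X_0=-c\big).
\]
Integrate over $|c|>\rho$. By invariance, the integral of the right side is at most $\pi(0)\operatorname{vol}\Bb(0,r)$.

Let $G_\rho$ be the event that $|Y|>2\rho$ and that no query point $x$ satisfies $0<|x-Y|\le2\rho$. On $G_\rho$, every $c\in\Bb(Y,r)$ has $|c|>\rho$, and no query falls in $A_c$. So the integral of the left side is at least $\E_\Id[W;G_\rho]\operatorname{vol}\Bb(0,r)$. Letting $r\to0$ gives $\E_\Id[W;G_\rho]=0$.

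Since $N$ is finite, $G_\rho$ increases to $\{Y\ne0\}$ as $\rho\downarrow0$. Hence $\mu_\Id(\R^d\setminus\{0\})=0$, which is false for Brownian motion.
\end{proof}

\subsection{Signed weights}

Fix a smooth nonzero function $f$ with $0\le f\le1$, supported in the unit ball centred at $(4,0,\dots,0)$. Write $f_{c,\rho}=f((\cdot-c)/\rho)$. The following estimate is proved in the Appendix.

\begin{lemma}\label{lem:hess}
There are $\delta_0,C>0$ with the following property. Let $\gamma$ be smooth and equal to $\Id$ outside a compact set, with modulus $\nu$. Suppose that for some $\delta\le\delta_0$ and $\lambda\ge1$,
\[
\|\gamma-\Id\|\le\delta,\qquad\int_0^Te^{-\lambda t}\frac{\nu(\sqrt t)}t\dd t\le\delta .
\]
If $0<\rho\le\lambda^{-1/2}e^{-\lambda T}$ and $u(t,x)=\E_\gamma[f_{c,\rho}(X_t)\mid X_0=x]$, then
\[
\big\|\nabla^2u(t,x)-\nabla^2(\varphi_t*f_{c,\rho})(x)\big\|\le C\delta\,\zeta(t),\qquad 0<t\le T,
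\]
where $\zeta(t)=e^{\lambda t}\rho\,(t+\rho^2)^{-3/2}$ satisfies $\int_0^T\zeta\le2e+2$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(b)]
We build coefficients from bumps with arbitrary signs, and show that each sign affects the law of $X_T$ over a range of distances. It suffices to construct them with modulus $C\omega$, since the construction may then be applied to $\omega/C$. Let $\delta>0$ be a small constant, fixed in Step 3.

\emph{Step 1: scales and heights.} Put
\[
r_i=8^{-2^i},\qquad w_i=\min\{\omega(r_i),\delta2^{-i}\},\qquad e_i=w_i-w_{i+1}\ge0 .
\]
Cauchy condensation gives $\sum2^i\omega(r_i)=\infty$, and hence $\sum2^iw_i=\infty$. As $w_i=\sum_{k\ge i}e_k$, it follows that $\sum2^ie_i=\infty$. This series still diverges when restricted to $\mathcal I=\{i\ge1:e_i\ge4^{-i}\}$, and its terms are at most $\delta$. Moreover,
\begin{equation}\label{eq:modsum}
\sum_{i\in\mathcal I}e_i\min\{1,s/r_i\}\le3\omega(s),\qquad s>0 .
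\end{equation}
Indeed, the terms with $r_i\le s$ sum to at most $\omega(s)$. For $i'<i$ in $\mathcal I$ we have $e_i/r_i\ge4^{-i}r_{i-1}^{-2}\ge2/r_{i-1}\ge2e_{i'}/r_{i'}$. So the remaining terms sum to at most twice the last of them, which is at most $\omega(r_i)s/r_i\le\omega(s)$.

\emph{Step 2: the coefficients.} Choose a smooth $\chi\ge0$, supported in $\Bb(0,1)$, whose translates by the lattice $d^{-1}\mathbb Z^d$ sum to $1$. Let
\[
\mathcal Z_i=r_id^{-1}\mathbb Z^d\cap\Bb(0,2\sqrt{dT}+1),\qquad\chi_{i,c}=\chi((\cdot-c)/r_i).
\]
Then $\sum_{c\in\mathcal Z_i}\chi_{i,c}\le1$, with equality on $\Bb(0,2\sqrt{dT})$. Whenever $\gamma\le2\Id$ we have $\E|X_s|^2\le2dT$, and so
\begin{equation}\label{eq:occupation}
\tfrac12\le\E_\gamma\sum_{c\in\mathcal Z_i}\chi_{i,c}(X_s)\le1,\qquad0\le s\le T .
\end{equation}

We shall choose finite blocks $\mathcal I_1,\mathcal I_2,\dots$ of $\mathcal I$, each lying beyond the previous one, with
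\[
\delta\le\sum_{i\in\mathcal I_n}2^ie_i\le2\delta .
\]
By Step 1, each block can begin as late as we wish. With $Q=\operatorname{diag}(1,-1,0,\dots,0)$ and signs $\vs=(\vs_{i,c})$, define
\[
\gamma_\vs=\Id+\sum_{n\ge1}\sum_{i\in\mathcal I_n}\sum_{c\in\mathcal Z_i}\vs_{i,c}\,e_i\,\chi_{i,c}\,Q .
\]
Then $\|\gamma_\vs-\Id\|\le\delta$, and $\gamma_\vs$ has modulus $C\omega$ by \eqref{eq:modsum}. Let $\gamma^n_\vs$ be the same sum truncated after block $n$. Let $\vs^{i,c}$ denote $\vs$ with the sign at $(i,c)$ reversed.

\emph{Step 3: the effect of the signs.} We claim that the blocks can be chosen so that
\begin{equation}\label{eq:effect}
\sum_{c\in\mathcal Z_i}\big|\mu_{\gamma_\vs}f_{c,8^{-k}}-\mu_{\gamma_{\vs^{i,c}}}f_{c,8^{-k}}\big|\ge c_1e_i
\end{equation}
for a constant $c_1>0$, every $\vs$, every $i$ in a block, and every integer $k\in(2^{i-1},2^i]$.

Suppose that $\gamma'$ is smooth and constant outside a compact set, and put $u'(t,x)=\E_{\gamma'}[f_{c,\rho}(X_t)\mid X_0=x]$. This function has bounded derivatives and solves the backward equation for $\gamma'$. It\^o's formula gives
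\begin{equation}\label{eq:duhamel}
\mu_\gamma f_{c,\rho}-\mu_{\gamma'}f_{c,\rho}=\tfrac12\,\E_\gamma\int_0^T(\gamma-\gamma')(X_s):\nabla^2u'(T-s,X_s)\dd s .
\end{equation}

Suppose that the first $n-1$ blocks have been chosen. The finitely many fields $\gamma^{n-1}_\vs$ have a common Lipschitz constant $L$. Choose $\lambda\ge1$ with $L\int_0^\infty e^{-\lambda t}t^{-1/2}\dd t\le\delta$. Whatever block $\mathcal I_n$ we take, $\gamma^n_\vs$ has the modulus
\[
\nu(s)=Ls+C\sum_{i\in\mathcal I_n}e_i\min\{1,s/r_i\}.
\]
Since $\int_0^T\min\{1,\sqrt t/r_i\}t^{-1}\dd t\le C2^i$, the hypotheses of Lemma~\ref{lem:hess} hold with $C\delta$ in place of $\delta$. Begin $\mathcal I_n$ so late that all the associated scales $\rho=8^{-k}$ satisfy $\rho\le\lambda^{-1/2}e^{-\lambda T}$ and $2\rho^2\le T$.

Fix such $i$ and $k$, and note that $\rho\ge r_i$. For $x\in\Bb(c,r_i)$,
\[
Q:\nabla^2(\varphi_t*f_{c,\rho})(x)=\int\frac{y_1^2-y_2^2}{t^2}\,\varphi_t(y)\,f_{c,\rho}(x+y)\dd y .
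\]
On the support of the integrand, $y/\rho$ is within distance $2$ of $(4,0,\dots,0)$, so $y_1^2-y_2^2\ge4\rho^2$. The integral is therefore nonnegative for all $t$. By scaling it is at least $c_0\rho^{-2}$ for $t\in[\rho^2,2\rho^2]$, where $c_0>0$ depends only on $d$ and $f$.

Apply \eqref{eq:duhamel} with $\gamma=\gamma^n_\vs$ and $\gamma'=\gamma^n_{\vs^{i,c}}$, so that $\gamma-\gamma'=2\vs_{i,c}e_i\chi_{i,c}Q$. Lemma~\ref{lem:hess} gives
\[
\big|\mu_\gamma f_{c,\rho}-\mu_{\gamma'}f_{c,\rho}\big|\ge e_i\int_0^T\E_\gamma[\chi_{i,c}(X_{T-t})]\Big(c_0\rho^{-2}\one_{[\rho^2,2\rho^2]}(t)-C\delta\zeta(t)\Big)\dd t .
\]
Sum over $c$ and use \eqref{eq:occupation}. The result is at least $e_i(c_0/2-C\delta)$, which is at least $c_0e_i/4$ once $\delta$ is fixed small enough.

This proves \eqref{eq:effect} on block $n$ for the truncated coefficients. It involves only finitely many smooth fields and test functions. Also $\|\gamma_\vs-\gamma^n_\vs\|\le w_{\min\mathcal I_{n+1}}$. By \eqref{eq:duhamel}, if $\mathcal I_{n+1}$ begins late enough, then \eqref{eq:effect} holds on block $n$ with $c_1=c_0/8$, whatever the later blocks and signs. This completes the inductive choice.

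\emph{Step 4: counting queries.} For $k\in(2^{i-1},2^i]$ and $c\in\mathcal Z_i$, let
\[
a_{k,c}(\vs)=\E_{\gamma_\vs}\big[|W|f_{c,8^{-k}}(Y);\ \text{some query lies in }\Bb(c,r_i)\big].
\]
By indistinguishability, the summand in \eqref{eq:effect} is at most $a_{k,c}(\vs)+a_{k,c}(\vs^{i,c})$.

If $x\in\Bb(c,r_i)$ and $f_{c,8^{-k}}(Y)>0$, then $2\cdot8^{-k}\le|x-Y|\le6\cdot8^{-k}$. So a query point $x$ and the output $Y$ determine $k$, and hence $i$. They leave at most $C$ possibilities for $c$. Therefore
\[
\sum_{k,c}a_{k,c}(\vs)\le C\,\Psi(\vs),\qquad\text{where }\Psi(\vs):=\E_{\gamma_\vs}[|W|N].
\]
Now average uniformly over the signs in any $n$ blocks, keeping all other signs fixed. Reversing one of the averaged signs preserves the average. There are $2^{i-1}$ values of $k$ for each $i$, so \eqref{eq:effect} yields
\begin{equation}\label{eq:average}
\text{average of }\Psi\ \ge\ c\,n\delta .
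\end{equation}

\emph{Step 5: a single bad coefficient.} The function $\Psi$ is Borel on the compact space of sign sequences. Suppose that it is finite everywhere. By Baire's theorem, some set $\{\Psi\le M\}$ is comeagre in a cylinder determined by finitely many blocks. The sign changes within the next $n$ blocks form a finite group of homeomorphisms of this cylinder. So some entire orbit of the group lies in $\{\Psi\le M\}$. For large $n$ this contradicts \eqref{eq:average}.
\end{proof}

\section{Illustrations}\label{sec:examples}

\subsection{The setting of continuous-time importance sampling}

Write $|y|_x=|\sigma(x)^{-1}y|$. Both cases of \cite[Theorem 6.4]{FLRS} assume that $|b(x)|_x\le C$. Conditions (v) and (vi) of Assumption 5 there, or alternatively condition (vii), give for some $\beta\in(0,1]$
\begin{equation}\label{eq:intrinsic}
\big\|\sigma(x)^{-1}\gamma(y)\sigma(x)^{-T}-\Id\big\|\le C|y-x|_x^\beta\qquad\text{when }|y-x|_x\le1 .
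\end{equation}
For a small constant $\rho$, the matrices $\gamma(y)$ with $|y-x|_x\le\rho$ are therefore within a factor of two of $\gamma(x)$. Applying \eqref{eq:intrinsic} at $y'$ in place of $x$ gives Assumption~\ref{ass}(i), with constant $\rho_x$ and $\Lambda_x$ and with $\omega_x(r)=C'r^\beta$. So Theorem~\ref{thm:main}(b) applies, without the derivative conditions of \cite{FLRS}. The coefficients of \cite{BJL} satisfy Assumption~\ref{ass} with constant bounds and a linear modulus, so they too fall under (b).

\subsection{Unbounded drift}

Let $\gamma$ be bounded, uniformly elliptic and uniformly Dini continuous. Let $b$ be Borel with $|b(t,x)|\le C(1+|x|)^k$, and suppose that $X$ does not explode. Theorem~\ref{thm:main}(a) applies with $F(y)=C'(1+|y|)^{2k}$. The expected cost is thus $O(m+T)$ whenever the moments of order $2k$ are bounded in time.

\subsection{Bivariate CIR model}

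Section 8.3 of \cite{FLRS} studies numerically a correlated Cox--Ingersoll--Ross process that lies outside the theory of that paper:
\[
\mathrm dX_{i,t}=\kappa_i(\theta_i-X_{i,t})\dd t+s_i\sqrt{X_{i,t}}\dd B_{i,t},\qquad i=1,2 .
\]
The parameters are positive, and the Brownian motions have correlation in $(-1,1)$. Assume that $2\kappa_i\theta_i>s_i^2$, as holds for the values used there. Then $X$ stays in $D=(0,\infty)^2$.

Put $\underline x=\min\{x_1,x_2,1/x_1,1/x_2\}$ and $\rho_x=c\,\underline x^{1/2}$, with $c$ small. On $E(s,x)$ each $y_i$ is within a factor of two of $x_i$. So Assumption~\ref{ass} holds with $\Lambda_x=C\underline x^{-1/2}$ and $\omega_x(r)=C\underline x^{-1/2}r$, and we may take $F(y)=C\sum_i(y_i+1/y_i)$.

The means $\E X_{i,t}$ are bounded. It\^o's formula for $\log X_i$, with localisation and the bound $\log y\le y$, gives
\[
(\kappa_i\theta_i-s_i^2/2)\int_0^T\E[1/X_{i,t}]\dd t\le C(1+T).
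\]
Hence Algorithm 2 samples this process exactly with expected cost $O(m+T)$.

\section{Discussion}\label{sec:discussion}

For classes defined by a modulus of continuity in dimension at least two, the Dini condition decides whether discretisation error can be removed. When it holds, exact samples are available from local information alone. When it fails, exact simulation is impossible and unbiased weighting is unstable.

The converse concerns algorithms that must work on a whole class and that see the coefficients only through queries. It does not preclude sampling a particular non-Dini diffusion whose structure is known. It also says nothing about $d=1$, or about how much regularity in time is needed. We have not treated bridges, for which \cite{BJL} remains the reference, and we do not claim that our powers of $d$ are optimal. Finally, the absolute constants were chosen to keep the proofs short, and they would have to be improved substantially for practical use.

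\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:p}]
Constants in this proof are absolute. Assume $\eps\le1/800$, and let $M$ be symmetric with $\|M-\Id\|\le\eps/d$. Since $v=1+1/(400d)$, we have $\varphi_M(z)\le2e^{-c|z|^2/d}\psi_1(z)$. Consequently
\begin{equation}\label{eq:gauss}
(1+|z|^2/d)^2\varphi_M(z)\le C\psi_1(z).
\end{equation}
For any matrix $A$,
\[
|A:\nabla^2\varphi_M(z)|\le C\|A\|(d+|z|^2)\varphi_M(z),\qquad|\nabla\varphi_M(z)|\le C|z|\varphi_M(z).
\]
The derivative of $\varphi_M$ with respect to $M$ in a symmetric direction $A$ is $\frac12A:\nabla^2\varphi_M$. Integrating along the segment from $\Id$ to $M$ and using \eqref{eq:gauss} gives $|\varphi_M-\varphi_1|\le C\eps\psi_1$.

For $u=t-s>0$ define
\begin{align*}
Z(s,x;t,y)&=\varphi_{u\gamma(t,y)}(y-x),\\
H(s,x;t,y)&=\tfrac12\big(\gamma(s,x)-\gamma(t,y)\big):\nabla_x^2Z+b(s,x)\cdot\nabla_xZ .
\end{align*}
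Thus $H=(\partial_s+\mathcal L)Z$, where $\mathcal L$ is the generator acting on $x$. With $z=(y-x)/\sqrt u$, concavity and $\ell\ge\sqrt d$ give
\[
\|\gamma(s,x)-\gamma(t,y)\|\le\omega\big(\sqrt u(1+|z|)\big)\le(1+|z|/\sqrt d)\,\omega(\ell\sqrt u).
\]
Combining these bounds with \eqref{eq:flat}, we obtain
\begin{equation}\label{eq:ZH}
|Z-\varphi_u(y-x)|\le C_1\eps\,\psi_u(y-x),\qquad|H|\le C_1\eps\,k(u)\,\psi_u(y-x),
\end{equation}
where
\[
k(u)=\frac{\omega(\ell\sqrt u)}{4u\,\Omega(\ell)}+\frac1{4\sqrt u},\qquad0<u<1 .
\]
This is a probability density. For $U$ uniform, it is the equal mixture of the laws of $U^2$ and $(\Omega^{-1}(U\Omega(\ell))/\ell)^2$.

We identify the transition law by the argument of \cite{BP}. Write $Z_{s,t}$ and $H_{s,t}$ for the integral operators with these kernels, and $P_{s,t}$ for the transition operator. For continuous compactly supported $f$, the function $Z_{s,t}f(x)$ is smooth in $(s,x)$ for $s<t$, and tends uniformly to $f(x)$ as $s\uparrow t$. It\^o's formula and \eqref{eq:ZH} give
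\[
P_{s,t}f=Z_{s,t}f+\int_s^tP_{s,r}H_{r,t}f\dd r .
\]
Both sides are integrals of $f$ against finite measures, so the identity extends to bounded Borel $f$. After $n$ iterations the remainder is at most $(C_1\eps)^n\|f\|_\infty$. If $C_1\eps<1$, it follows that $P_{s,t}$ has the density
\[
p(s,x;t,y)=Z(s,x;t,y)+\sum_{n\ge1}\int Z(s,x;t_1,x_1)\prod_{i=1}^nH(t_i,x_i;t_{i+1},x_{i+1}).
\]
Here $(t_{n+1},x_{n+1})=(t,y)$, and the integral is over $s<t_1<\dots<t_n<t$ and $x_1,\dots,x_n\in\R^d$.

To estimate the series, draw $n\ge1$ with probability $2^{-n}$, and draw $u_1,\dots,u_n$ independently from $k$. Set $t_i=t_{i+1}-u_i$. If $t_1\le s$, return $\hat p=Z(s,x;t,y)$. Otherwise draw $x_1,\dots,x_n$ from the Brownian bridge with variance parameter $v$ from $(s,x)$ to $(t,y)$, and return
\[
\hat p=Z(s,x;t,y)+2^n\psi_{t-s}(y-x)\,\frac{Z(s,x;t_1,x_1)}{\psi_{t_1-s}(x_1-x)}\prod_{i=1}^n\frac{H(t_i,x_i;t_{i+1},x_{i+1})}{k(u_i)\,\psi_{u_i}(x_{i+1}-x_i)} .
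\]
This estimator is unbiased and costs $O(n)$. If $C_1\eps\le1/40$, then by \eqref{eq:compare} and \eqref{eq:ZH} its second term has absolute value at most $2(2C_1\eps)^n\psi_{t-s}(y-x)$. Hence
\[
|\hat p-\varphi_{t-s}(y-x)|\le5C_1\eps\,\psi_{t-s}(y-x)\le\tfrac18\psi_{t-s}(y-x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hess}]
Take $\delta_0\le1/2$ and put
\[
\Gamma(t,x)=e^{\lambda t}\rho^{d-1}(t+\rho^2)^{-1/2}\varphi_{4(t+\rho^2)}(x-c).
\]
For $\|M-\Id\|\le1/2$ and $j\in\{2,4\}$,
\[
\|\nabla^j(\varphi_{tM}*f_{c,\rho})(x)\|\le C\rho^d(t+\rho^2)^{-j/2}\varphi_{4(t+\rho^2)}(x-c).
\]
To see this, put the derivatives on $f_{c,\rho}$ when $t\le\rho^2$, and on the Gaussian otherwise. Differentiating in $M$ as in the previous proof, we deduce that for $\|M-\Id\|\le\delta$,
\begin{equation}\label{eq:frozen}
\|\nabla^2(\varphi_{tM}*f_{c,\rho})\|\le C\Gamma,\qquad
\|\nabla^2((\varphi_{tM}-\varphi_t)*f_{c,\rho})\|\le C\delta\,\Gamma .
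\end{equation}

The function $u$ is smooth with bounded derivatives and solves $\partial_tu=\frac12\gamma:\nabla^2u$. Fix $x$ and put $M=\gamma(x)$. Duhamel's formula for the constant matrix $M$, differentiated twice and evaluated at $x$, gives
\[
\nabla^2u(t,x)=\nabla^2(\varphi_{tM}*f_{c,\rho})(x)+\frac12\int_0^t\!\!\int\nabla^2\varphi_{sM}(x-y)\,\big[(\gamma(y)-M):\nabla^2u(t-s,y)\big]\dd y\dd s .
\]
By concavity, $\|\nabla^2\varphi_{sM}(y)\|\,\nu(|y|)\le C\nu(\sqrt s)s^{-1}\varphi_{4s}(y)$. So the last term is bounded in norm by $\mathcal Kq(t,x)$, where $q=\|\nabla^2u\|$ and
\[
\mathcal Kq(t,\cdot)=C\int_0^t\frac{\nu(\sqrt s)}s\,\varphi_{4s}*q(t-s,\cdot)\dd s .
\]

The function $e^{-\lambda s}\nu(\sqrt s)/s$ decreases in $s$, whereas $(t-s+\rho^2)^{-1/2}$ increases. Chebyshev's integral inequality therefore gives
\[
\int_0^te^{-\lambda s}\frac{\nu(\sqrt s)}s(t-s+\rho^2)^{-1/2}\dd s\le\frac\delta t\int_0^t(s+\rho^2)^{-1/2}\dd s\le2\delta(t+\rho^2)^{-1/2}.
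\]
Hence $\mathcal K\Gamma\le C\delta\Gamma$. Also $\mathcal Ke^{\lambda t}\le C\delta e^{\lambda t}$, so $\mathcal K^nq\to0$ when $\delta_0$ is small, because $q$ is bounded. Iterating $q\le C\Gamma+\mathcal Kq$ now gives $q\le2C\Gamma$, and thus $\mathcal Kq\le C'\delta\Gamma$. Together with \eqref{eq:frozen}, this bounds the difference in the statement by a constant times $\delta\Gamma$.

Since $d\ge2$, we have $\Gamma(t,x)\le C\zeta(t)$. Finally, splitting the integral at $t=1/\lambda$ gives $\int_0^T\zeta\le2e+2e^{\lambda T}\rho\sqrt\lambda\le2e+2$.
\end{proof}

\end{document}
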